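\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title{Unboundedness of eigenfunctions on a compact hyperbolic surface}
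\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every compact hyperbolic surface the sup norms of the
normalized Laplace eigenfunctions tend to infinity. More precisely, their
$L^p$ norms are eventually at least $c\sqrt p$, which is the order predicted
by the random wave model. The proof uses the mass of the eigenfunctions in
geodesic tubes to find a Gaussian component at the scale of the wavelength.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected hyperbolic surface without boundary, with area
measure normalized to have mass one. Let $e_j$ be any orthonormal basis of
eigenfunctions, with $-\Delta e_j=\lambda_j^2e_j$ and $\lambda_j\to\infty$.

The $L^p$ norms of the $e_j$ measure how far they are from being evenly spread.
Bourgain \cite{Bo} and Sogge \cite{So} showed that on a closed surface, for
$2<p<6$, these norms have the largest possible growth exactly when the
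eigenfunctions concentrate in geodesic tubes. Ariturk \cite{Ar} proved this
for surfaces with concave boundary. Here we use geodesic tubes to study the
opposite question, which is how small the norms can be.

Berry's random wave model \cite{Be} predicts that the values of $e_j$ become
Gaussian. The $L^p$ norm of a standard Gaussian variable is comparable to
$\sqrt p$. We prove a lower bound of this order.

\begin{Theorem}\label{main}
There is a constant $c>0$, depending only on $M$, such that for $2\le p<\infty$,
\[
\liminf_{j\to\infty}\|e_j\|_{L^p(M)}\ge c\sqrt p .
\]
\end{Theorem}

Letting $p\to\infty$ gives the following.

\begin{Corollary}\label{sup}
On every compact hyperbolic surface, $\|e_j\|_{L^\infty(M)}\to\infty$.
\end{Corollary}

A flat torus has a uniformly bounded basis of eigenfunctions. Toth-Zelditch
\cite{TZ} studied which other manifolds have uniformly bounded eigenfunctions,
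and proved flatness under hypotheses of quantum integrability. For hyperbolic
surfaces, the earlier results we know of are arithmetic. Iwaniec-Sarnak
\cite{IS} and Mili\'cevi\'c \cite{Mi} found subsequences of Hecke
eigenfunctions whose sup norms grow. Corollary \ref{sup} needs no arithmetic
and allows no exceptional subsequence. Ingremeau \cite{In} observed that it
would follow from the local form of Berry's conjecture, which was also
formulated by Abert-Bergeron-Le Masson \cite{ABL}. In the direction of that
conjecture, Wang-Zhang \cite{WZ} proved that the third moments tend to zero in
negative curvature. Our argument gives no rate in Corollary \ref{sup}, and it
does not cover variable curvature or boundaries.

The proof has two parts. The first concerns the limits of eigenfunctions at the
scale $\lambda_j^{-1}$. A \emph{system} is a standard probability space with a
measure preserving action $T_x$ of $\R^2$. A function $f\in L^2$ has a spectral
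measure $\sigma_f$, given by
$\langle T_xf,f\rangle=\int e^{ix\cdot\xi}\,d\sigma_f$. We call $f$ a
\emph{wave} if $\sigma_f$ is carried by the unit circle and has no atoms.

\begin{Theorem}\label{gauss}
Let $F$ be a real wave in an ergodic system. Assume that for some $\alpha>0$,
we have $\sigma_F(I)\lesssim|I|^\alpha$ for all arcs $I$. Then the process
$(T_xF)_{x\in\R^2}$ is Gaussian.
\end{Theorem}

This is in the spirit of the theorem of Foia\c s-Str\u atil\u a \cite{FS} on
Kronecker sets. The proof must use more than the curvature of the circle,
because limits of theta sums \cite{Ma} give counterexamples on a parabola. It
follows the divergence of nearby orbits, an idea due to Ratner \cite{Ra}.

The second part supplies the hypothesis on $\sigma_F$. If the $L^p$ norms are
bounded and $p$ is large, then a geodesic tube of radius $r$ has mass at most
about $r$. We show that a fixed fraction of the mass then satisfies a better
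bound $r^{1+s}$. The threshold $r$ corresponds to the entropy bound of
Anantharaman-Nonnenmacher \cite{AN}. We use long products of cutoffs, as in
Anantharaman \cite{An} and Dyatlov-Jin \cite{DJ}. We pass the threshold by
exploiting the nonlinearity of the phase, as Bourgain-Dyatlov \cite{BD} did for
limit sets. Our tools for this are Vinogradov's method and an estimate of
Orponen-Puliatti-Py\"or\"al\"a \cite{OPP}.

\section{Reductions}

We may assume that $M$ is orientable. Taking real or imaginary parts, we may
also assume that $e=e_j$ is real. Let $P=\sqrt{-\Delta-1/4}$, restricted to high
frequencies, and write $Pe=h^{-1}e$ and $U(t)=e^{-itP}$. We will choose a small
absolute constant $s$ in Section 4, with $1/s$ an integer. Set
\[
\eps=s^2/10,\qquad \rho=\tfrac12-\eps,\qquad N=\rho\log(1/h),\qquad m=sN/10 .
\]

Let $g_t$ be the geodesic flow. For a compact interval $I$, define
$d_I(z,z')=\max_{t\in I}d(g_tz,g_tz')$ on $S^*\HH$, and use the quotient
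distance on $S^*M$. An \emph{$I$-tube} $\cT_I(z)$ is a unit ball for $d_I$. A
$[-n,n]$-tube has length about one and width about $e^{-n}$. A ball of bounded
radius is covered by boundedly many tubes. If $I$ meets $J$, then the
intersection of an $I$-tube and a $J$-tube is covered by boundedly many
$(I\cup J)$-tubes.

A function $a$ on $S^*M$ is \emph{adapted} to $I=[t-n,t+n]$ if
$|\partial^\beta(a\circ g_{-t})|\le C_\beta e^{n|\beta|}$. It is then adapted to
every larger interval. By mollification, any set has a cutoff adapted to $I$
which equals one on the set and is supported within bounded $d_I$-distance of
it.

We extend functions homogeneously and cut them off near $S^*M$. Functions
adapted to $[-N,N]$ then lie in the semiclassical symbol class $S_\rho$, and we
use its standard calculus \cite{Zw}. In particular, symbols with disjoint
supports compose to $O(h^\infty)$. If $a$ is adapted to $I$ and
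$I\subset[\tau-N,\tau+N]$, put
\[
\Op_\tau(a)=U(-\tau)\Op(a\circ g_{-\tau})U(\tau).
\]
The symbols $a\circ g_{-\tau}$ are bounded in $S_\rho$ for all such $\tau$. So
Egorov's theorem shows that $\Op_\tau(a)$ is independent of $\tau$ up to
$O(h^\eps)$, and that supports of full symbols are transported by the flow up
to $O(h^\infty)$. The same facts hold on $\HH$.

Let $\mu$ be the positive (anti-Wick) measure of $e$, projected to $S^*M$. Thus
$\langle\Op(a)e,e\rangle=\int a\,d\mu+O(h^\eps)$ for $a$ adapted to $[-N,N]$.
Suppose that $p\ge2/s$ and $\|e\|_p\le A$. Then
\begin{equation}\label{frost}
\mu(\cT_I(z))\le CA^2e^{-(1-s)|I|/2}\qquad\text{for }I\subset[-N,N].
\end{equation}
Indeed, the left side is at most $C\|\Op(a)e\|^2+O(h^\infty)$, where $a$ is a
cutoff to the doubled tube. Move $a$ to the midpoint of $I$ by Egorov's theorem.
It then lies over a set of area $O(e^{-|I|/2})$, and H\"older's inequality gives
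\eqref{frost}.

Given $n_0$, let $\cG$ be the set of $z$ such that
\[
\mu(\cT_{[-n,n]}(z))<e^{-(1+s)n}\qquad\text{for all integers }n_0\le n\le N-m .
\]

\begin{Proposition}\label{tubes}
There is a $c>0$, depending only on $M$, with the following property. For every
$A$ there is an $n_0$ such that \eqref{frost} implies $\mu(\cG)\ge c$ when $h$
is small.
\end{Proposition}

We will prove Theorem \ref{gauss} in Section 3 and Proposition \ref{tubes} in
Sections 4 and 5. We now show that they imply Theorem \ref{main}. The link is a
microlocal Kakeya-Nikodym estimate of the kind used by Blair-Sogge \cite{BS}.

It suffices to take $p\ge2/s$ and a sequence of eigenfunctions with
$\|e\|_p\le A$, and to show that $A\ge c\sqrt p$. In this section, constants
depend on $A$ only when we write $C_A$. In the upper half-plane, let
\[
\varphi(z,\xi)=\log\frac{\operatorname{Im}z}{|z-\xi|^2},\qquad
\cP f(z)=h^{-1/2}\int e^{(i/h+1/2)\varphi(z,\xi)}f(\xi)\,d\xi .
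\]
We take $z$ in a small disc and $\xi$ in a short interval $I_0$. Then $\cP$ is
bounded on $L^2$, and $\cP f$ solves the same equation as $e$. The canonical
relation of $\cP$ is given by
$\kappa(z,d_z\varphi)=(\xi,-\partial_\xi\varphi)$, and the fibers of $\kappa$
are geodesics. Let $\chi\ge0$ be a cutoff in the disc and let $f=\cP^*(\chi e)$,
smoothly cut off to $I_0$.

Let $W:L^2(\R)\to L^2(\R^2_{\xi,\eta})$ be the isometric wave packet transform,
with a compactly supported window of width $h^{1/2}$. Put
$\mu'=|Wf|^2\,d\xi d\eta$. Microlocally $e$ is in the range of $\cP$. Also
$\cP^*\Op(a)\cP$ is pseudodifferential, and its principal symbol is a positive
weighted integral of $a$ over the fibers of $\kappa$. So when tested against
$S_\rho$, the measure $\mu'$ equals $\kappa_*(w\mu)+o(1)$. Here $w\ge0$ is a
fixed smooth function, positive where the cutoffs are positive. For the same
reason, $\mu'(Q)\le C\kappa_*\mu(2Q)+O(h^\infty)$ for squares $Q$ of side at
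least $h^\rho$.

Finitely many such charts cover $S^*M$. Let $\cG'$ be the
$h^\rho$-neighborhood of $\kappa(\cG)$. By Proposition \ref{tubes}, in one of
the charts
\begin{equation}\label{good}
\mu'(\cG')\ge c,\qquad \mu'(\cG'\cap Q)\le C_A\nu^{1+s}
\end{equation}
for all squares $Q$ of side $\nu\ge\nu_0:=e^{-(N-m)}$. For dyadic intervals
$I\subset I_0$, let $f_I=W^*(1_{\cG'}1_{\xi\in I}Wf)$. Then
\begin{equation}\label{corr}
\|f_{I_0}\|\le C,\qquad
\operatorname{Re}\langle\chi\cP f_{I_0},e\rangle\ge c ,
\end{equation}
since the inner product is $\mu'(\cG')+o(1)$ once we restrict $\cG'$ to the
region where the cutoff in $\xi$ equals one. We claim that for fixed $\delta$,
\begin{equation}\label{four}
\sum_{|I|=\delta}\int\chi|\cP f_I|^4\le C_A\delta^s+o(1).
\end{equation}

To see this, split $f_I\otimes f_I=\sum_\nu\mathbf F_\nu$ according to the
distance between the $\xi$-centers of the two packets. This distance is about
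$\nu$ for dyadic $\nu_0<\nu\lesssim\delta$, and at most $\nu_0$ in the last term.
If the $\eta$-centers differ by more than $C\nu$, then the images of the two
packets under $\cP$ have product $O(h^\infty)$, by nonstationary phase. After
discarding these pairs, \eqref{good} gives
$\|\mathbf F_\nu\|^2\le C_A\nu^{1+s}\mu'(I\times\R)$. The phase $\varphi$
satisfies the Carleson-Sj\"olin condition. So Sogge's bilinear estimate, in the
form of \cite[Lemma 3.4]{Ar}, gives
\[
\int\chi(z)\,|(\cP\otimes\cP)\mathbf F_\nu(z,z)|^2
\le C\nu^{-1}\|\mathbf F_\nu\|^2\qquad(\nu>\nu_0).
\]
For the last term, fix $\xi-\xi'$ and use the linear $L^2$ bound and the
Cauchy-Schwarz inequality. This gives the constant $Ch^{-1}\nu_0$ in place of
$C\nu^{-1}$. Since $\nu_0^{2+s}=o(h)$, summing over $\nu$ proves \eqref{four}.

Now choose $z$ at random with density proportional to $\chi$. Evaluate $e$ and
all the $\cP f_I$ at $z+h(\operatorname{Im}z)x$, for $x\in\R^2$. Along a
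subsequence, these random functions converge in law, jointly with $z$. The
limits are stationary solutions of $\Delta F+F=0$. We obtain a system with
functions $F$ and $F_I$, in which $z$ is invariant. The spectrum of $F_I$ lies
in the arc of directions from $z$ to $\bar I$, and $F_{I_0}$ is the sum of the
$F_I$ of any one generation. Let $F'=\operatorname{Re}F_{I_0}$. By \eqref{corr}
and \eqref{four},
\[
\|F\|_p\le CA,\qquad \|F'\|_2\le C,\qquad \E FF'\ge c,\qquad
\sum_{|I|=\delta}\E|F_I|^4\le C_A\delta^s .
\]
By the last inequality, in almost every ergodic component we have
$\|F_I\|_2^2\lesssim|I|^{s/4}$ for all $I$. So $F'$ is Gaussian there, by
Theorem \ref{gauss}.

Work in a component where $F'\ne0$, and let $Z=F'/\|F'\|_2$. The $k$th Hermite
polynomial of $Z$ has spectral measure proportional to $\sigma_Z^{*k}$. For
$k\ne1$, this gives no mass to the circle, because $\sigma_Z$ has no atoms. So
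these polynomials are orthogonal to $F$, and $\E(F\mid Z)=\E(FZ)Z$. This yields
$\|F\|_p\ge c\sqrt p\,|\E FZ|$ in the component. The mean square of $\E FZ$ over
the components is at least $c$, because $\E FF'\ge c$ and $\|F'\|_2\le C$. Hence
$A\ge c\sqrt p$, as required.

\section{Proof of Theorem 1.3}

We assume that the theorem fails. We will construct a wave whose samples form
very few patterns on large balls, and then show that this is impossible.

\subsection*{Products of waves}
The first lemma is a version of Zygmund's $L^4$ inequality \cite{Zy}.

\begin{Lemma}\label{prod}
For orthonormal waves $w_a$ in an ergodic system,
\[
\Big\|\sum c_{ab}(w_aw_b-\E w_aw_b)\Big\|_2^2\le C\sum|c_{ab}|^2 .
\]
In particular, $\|w\|_4\le C\|w\|_2$ for every wave. Also, for small $\delta$, the
spectral measure of $ww'-\E ww'$ gives the disc $\{|k|\le\delta\}$ mass at most
$C(\sigma_w\times\sigma_{w'})\{|\xi+\xi'|\le C\delta\}$.
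\end{Lemma}

\begin{proof}
Take a Whitney decomposition of $\{\xi'\ne\pm\xi\}$ into products $I\times I'$
of dyadic arcs. Let $\tau(\omega,\omega')$ be the spectral projection of
$\sum c_{ab}w_a\otimes w_b$ to one of them, with $|I|=|I'|=\delta$. Let $Q$ be an
$R\times\delta R$ rectangle pointing in the direction of $I$. Let
$\chi_Q\ge1_Q$ be a rescaled Schwartz function with Fourier support in the dual
rectangle $Q^*$. Then
\[
\Theta(x,x')=\chi_Q(x)\chi_Q(x')\tau(T_x\omega,T_{x'}\omega)
\]
has Fourier support in $(I+Q^*)\times(I'+Q^*)$. For large $R$, these sets have
thickness $O(1/R)$ and their directions differ by about $\delta$. So
$|(I+Q^*)\cap(k-I'-Q^*)|\le C|Q|^{-1}$ for all $k$. Plancherel's theorem gives
$\int|\Theta(x,x)|^2\le C|Q|^{-1}\iint|\Theta|^2$. Divide by $|Q|$ and let
$R\to\infty$. By the ergodic theorem,
$\E|\tau(\omega,\omega)|^2\le C\|\tau\|_2^2$.

The sets $I+I'$ avoid the origin and have bounded overlap. So the sum of the
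Whitney pieces converges in $L^2$, has mean zero, and satisfies both bounds. It
remains to check that for $w\otimes w'$, this sum is $ww'-\E ww'$. We may assume
each wave lives on a short arc. A partial sum differs from $ww'$ by
$\sum w_Iw'_{I'}$, where $|I|=|I'|=\delta$ and $I'$ is within $O(\delta)$ of
$\pm I$. If the arcs are nearly antipodal, this remainder converges in $L^1$ and
has spectrum in $\{|k|\le C\delta\}$. So its limit is invariant, hence constant.
Taking $w'=\bar w$ proves the $L^4$ bound. If the arcs are nearly equal, the
terms of the remainder have spectra of bounded overlap. By the $L^4$ bound, its
squared norm is at most $C\sum\sigma_w(I)\sigma_{w'}(I')$, which tends to zero.
\end{proof}

\subsection*{An extremal wave}
Real linear combinations of translates of $F$ satisfy the hypothesis of Theorem
\ref{gauss}. So we may assume $\E e^{iF}\ne e^{-\|F\|^2/2}$. Put
$\sigma=\sigma_F$.

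In a self-joining of a system, write $f^{(1)}$ and $f^{(2)}$ for the two copies
of $f$. If $\cH$ is a closed space of waves, the joining defines a contraction
$J$ of $\cH$ by $\langle Jf,f'\rangle=\E f^{(1)}\overline{f'^{(2)}}$.

\begin{Lemma}\label{group}
There are an ergodic system $Y$, a Lie group $G$ of automorphisms of $Y$ whose
center contains the translations, and a nonzero closed $G$-invariant space $\cH$
of waves on which $G$ acts faithfully, with the following properties.

\noindent{\rm(a)} The vectors with $\sigma_f\le C_f\sigma$ are dense in $\cH$.

\noindent{\rm(b)} For each neighborhood $\mathcal O$ of $1$ in $G$, there are a
finite tuple $\ff$ in $\cH$ and $\epsilon>0$ such that every ergodic self-joining
with $\|\ff^{(1)}-\ff^{(2)}\|<\epsilon$ has $J\in\mathcal O$.
\end{Lemma}

\begin{proof}
Call a real wave $u$ in an ergodic system \emph{admissible} if
$\sigma_u\le\sigma$. In any one system, the admissible waves form a convex set.
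Choose $\theta$ and $\eta>0$ so that the functional
\[
\Phi(u)=e^{\|u\|^2/2}\,\E\cos(u+\theta)-\cos\theta-\eta\|u\|^2
\]
is positive at $F$.

The supremum of $\Phi$ over all admissible waves is attained. Indeed, the
processes $(T_xu)$ of a maximizing sequence converge in law along a subsequence.
Their fourth moments are bounded, so their covariances converge. By Lemma
\ref{prod}, the averages of $u\,T_xu$ over large discs have uniformly small
variance. So almost every ergodic component of the limit has the same covariance,
and one of them is a maximizer. Call it $u$. It is nonzero.

On the real waves of an ergodic system, the Hessian of $\Phi$ at an admissible
$v$ is $K_v-2\eta$, where
\begin{multline*}
e^{-\|v\|^2/2}\langle K_vw,w\rangle
=\langle v,w\rangle^2\,\E\cos(v+\theta)-2\langle v,w\rangle\,\E w\sin(v+\theta)\\
-\E(w^2-\E w^2)\cos(v+\theta).
\end{multline*}
By Lemma \ref{prod}, $K_v$ is bounded and Lipschitz in $v$ in the Hilbert-Schmidt
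norm, uniformly over all ergodic systems. On the segment between two maximizers,
the second derivative of $\Phi$ is nonnegative somewhere. So there is an
$\epsilon_0>0$ such that
\begin{equation}\label{hess}
\eta\|u'-u''\|\le\|K_v(u'-u'')\|
\end{equation}
whenever $u',u''$ are maximizers within $\epsilon_0$ of $v$.

In an ergodic extension, $K_v$ preserves the old space of waves and its
orthogonal complement. Pass to successive extensions which nearly maximize its
Hilbert-Schmidt norm, and take the inverse limit. Then $K_v$ vanishes on the
complement in all further extensions. Do this for a countable dense set of
admissible $v$, and iterate. We obtain an ergodic system $\Omega$ containing $u$
in which every admissible $v$ has this property. It follows that
\begin{quote}
$(*)$\quad any maximizer in an ergodic extension of $\Omega$ which is within
$\epsilon_0$ of an admissible wave of $\Omega$ is $\Omega$-measurable.
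\end{quote}
To see this, take an ergodic component of the relative square of the extension
over $\Omega$. The difference of the two copies of the maximizer is orthogonal to
$L^2(\Omega)$, so it vanishes by \eqref{hess}.

A \emph{copy} of $u$ is a wave whose process has the same law. Let $\cC$ be the
set of copies in $\Omega$ which are joined to $u$ by a finite chain of copies,
with steps less than $\epsilon_0$. It is closed and invariant under translations.
By \eqref{hess}, its closed $\epsilon_0$-balls are compact. By $(*)$, it does not
grow in ergodic extensions. Let $G_1$ be the group of automorphisms of the factor
generated by $\cC$ which commute with translations and preserve $\cC$, with the
topology of pointwise convergence on $\cC$. In an ergodic self-joining of $\Omega$
with $\|u^{(1)}-u^{(2)}\|<\epsilon_0$, we have $\cC^{(1)}=\cC^{(2)}$. So on this
factor, the joining is the graph of an element of $G_1$.

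If $\|gu-u\|\le\epsilon_0$, then induction along chains confines $g^{\pm1}v$ to a
compact set, for each $v\in\cC$. So these $g$ form a compact neighborhood of $1$.
By the Gleason-Yamabe theorem \cite{Ta}, $G_1$ has an open subgroup $G_2$ with
arbitrarily small compact normal subgroups $S$ such that $G_2/S$ is a Lie group.
Choose $u_1=u,u_2,\dots,u_r$ in $\cC$ and $\epsilon_1<\epsilon_0$ such that
$\max\|gu_i-u_i\|\le\epsilon_1$ implies $g\in G_2$. Let $P_S$ be the average over
$S$. As $S$ shrinks, $\|K_{u_i}(1-P_S)\|\to0$ by compactness. For $g\in S$ we have
$P_S(gu_i-u_i)=0$, so \eqref{hess} shows that a small $S$ fixes each $u_i$. By
normality it fixes $G_2u_i$.

Let $\cH$ be the closed complex span of the sets $G_2u_i$, let $Y$ be the factor
it generates, and let $G$ be the quotient of $G_2$ which acts faithfully on $\cH$.
Then $G$ is a Lie group and (a) holds. An ergodic self-joining of $Y$ lifts to one
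of $\Omega$. If it moves each $u_i$ by at most $\epsilon_1$, then $J$ lies in a
fixed compact subset of $G$. Adding finitely many vectors to the $u_i$ gives (b).
\end{proof}

\subsection*{Enlarging the group of translations}
Let $\mathfrak g$ be the Lie algebra of $G$. Consider an abelian subalgebra
$V\supset\R^2$, with basis $v_i$ and centralizer $\fz$. Diagonalize $V$ on $\cH$,
so that $v$ acts by $i\zeta(v)$ with $\zeta\in V^*$, and write
$\xi=\zeta|_{\R^2}$. The words ``almost every $\zeta$'' refer to this spectral
decomposition. Let $\cI$ be the ideal of real polynomials which vanish on the
spectrum, and let $\cN(\zeta)=\{\nabla p(\zeta):p\in\cI\}\subset V$.

Let $\cQ_k(V)$ be the space of $k$-linear maps $Q:V^k\to\fz$ such that, in each
slot and for each $p\in\cI$,
\[
\sum_i\partial_ip(\zeta)\,Q(\dots,v_i,\dots)=0
\]
as an operator on smooth vectors. Let $\fl$ be the space of $C\in\cQ_1(V)$ with
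values in $V$. This is the Lie algebra of the group of linear maps which preserve
$\cI$. Let $\cL\subset GL(V)$ be the identity component of that group.

\begin{Lemma}\label{alg}
We can choose $V$ so that the following hold.

\noindent{\rm(a)} If $0\ne k\in V^*$, then for almost every $\zeta$, $k$ does not
annihilate $\cN(\zeta)$, and $p(\zeta+k)\ne0$ for some $p\in\cI$.

\noindent{\rm(b)} $\cQ_1(V)=\fl$ and $\cQ_2(V)=0$.

\noindent{\rm(c)} The spectrum splits into finitely many pieces, on each of which
$L^*\zeta|_{\R^2}$ is a rotation of $\xi$ by an angle depending only on $L\in\cL$.
\end{Lemma}

\begin{proof}
Property (c) holds for any $V$. For $C\in\fl$ and $\zeta$ in the zero set of
$\cI$, regard $e^{tC^*}\zeta|_{\R^2}$ as a complex number. It is an exponential
polynomial in $t$ of modulus one on $\R$, so it has no complex zeros. Hence it
equals $e^{it\vartheta}\xi$, where $i\vartheta=i\vartheta_\zeta(C)$ is an
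eigenvalue of $C$. The linear functional $\vartheta_\zeta$ therefore takes finitely
many values. It is continuous in $\zeta$, so it is constant on the orbits of $\cL$.
Its level sets are the required pieces. This is where the circle differs from a
parabola.

Consider the subalgebras $V$ which satisfy (a) and for which the restriction
$\cQ_j(V)\to\cQ_j(\R^2)$ is injective for all $j\ge2$. One of them is $\R^2$,
because waves have no atoms. Choose a maximal one. Any $Q\in\cQ_k(\R^2)$ has the
form
\begin{equation}\label{planar}
Q(y_1,\dots,y_k)=(y_1\cdot\xi^\perp)\cdots(y_k\cdot\xi^\perp)\,B
\end{equation}
for some operator $B$. If $B\ne0$, its values span a space of dimension $k+1$. So
$\cQ_k(V)=0$ for large $k$. If all these spaces vanish, we are done. Otherwise let
$k$ be maximal with $\cQ_k(V)\ne0$. Take $0\ne Q\in\cQ_k(V)$, and let $V'$ be
spanned by $V$ and the values of $Q$. We claim that $V'=V$.

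First, $V'$ is abelian, because $[Q,Q]\in\cQ_{2k}(V)=0$. For $p\in\cI$, any slot,
and fixed vectors in the other slots, the polynomial
\[
p^Q(\zeta')=\zeta'\big(Q(\dots,\nabla p(\zeta),\dots)\big),\qquad\zeta=\zeta'|_V,
\]
vanishes on the spectrum of $V'$. Its gradient is $Q(\dots,\nabla p,\dots)$ modulo
$V$. Now (a) holds for $V'$. For a functional which is nonzero on $V$, this
follows from (a) for $V$. For a nonzero functional which vanishes on $V$, compose
it with $Q$ to get a nonzero functional on $V$, and use the polynomials $p^Q$.

Next, suppose $j\ge2$ and $0\ne Q'\in\cQ_j(V')$ restricts to zero on $V$. Choose
the least $i\ge1$ such that we get a nonzero map by inserting values of $Q$ in $i$
slots of $Q'$, and vectors of $V$ in the others. This map lies in
$\cQ_{j+i(k-1)}(V)$. For the outer slots this is clear. For the inner slots, apply
the defining condition of $Q'$ to $p^Q$. The part of $\nabla p^Q$ in $V$
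contributes nothing, by the minimality of $i$. Since $j+i(k-1)>k$, this is a
contradiction. So $V'$ belongs to our class, and $V'=V$.

It remains to exclude $k\ge2$. In that case, $Q$ restricts to a nonzero map
\eqref{planar}. For $y\in\R^2$ we have $C_y=Q(\cdot,y,\dots,y)\in\fl$, and
$\vartheta_\zeta(C_y)=b(\zeta)(y\cdot\xi^\perp)^{k-1}$, where $b$ is not almost
everywhere zero. For each $y$, this takes finitely many values. Using the two
coordinate vectors, we see that $\xi$ takes finitely many values on $\{b\ne0\}$.
This is impossible, because waves have no atoms.
\end{proof}

\subsection*{Limits at large scales}
Fix this $V$, with a Euclidean norm. Let $\mathbb B$ be its unit ball, with
normalized measure. Let $\cD$ be the dense subspace of vectors in $\cH$ which are
smooth for $\fz$, have compact spectrum in $V^*$, and satisfy
$\sigma_f\le C_f\sigma$.

Choose a tuple $\ff$ in $\cD$ such that $X\mapsto X\ff$ is injective on $\fz$. We
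require that its first entry $f_0$ is nonzero and lives on one piece in Lemma
\ref{alg}(c). Enlarge it so that Lemma \ref{group}(b) holds for a small
$\mathcal O$. Let $\Pi$ be the orthogonal projection onto the span of $\ff$ and
$\fz\ff$.

A \emph{joining operator} is the operator $J$ of an ergodic self-joining of $Y$,
when it commutes with $V$. Write $|J|=\|(J-1)\ff\|$. We have
$\|\ff^{(1)}-\ff^{(2)}\|^2=2\operatorname{Re}\langle(1-J)\ff,\ff\rangle$. So Lemma
\ref{group}(b) and Taylor's formula give
\begin{equation}\label{near}
|J|\le C\|\Pi(J-1)\ff\|,\qquad
J=e^X\text{ with }X\in\fz,\ |X|\approx|J|\text{ if }|J|\text{ is small.}
\end{equation}

A \emph{field} is a measurable family $(J_y)_{y\in V}$ of joining operators which
solves
\begin{equation}\label{transport}
\nabla p(\zeta)\cdot\nabla_yJ_y=0\qquad(p\in\cI)
\end{equation}
weakly. In the spectral decomposition, this says that $(J_yf)(\zeta)$ is invariant
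under translations of $y$ by $\cN(\zeta)$. We call $e^{Cy}g$ an \emph{exact} field
if $C\in\fl$ and $g$ is in the group generated by $\exp\fz$. The exact fields form
a group, which acts on fields by multiplication.

\begin{Lemma}\label{rigid}
If a field has $\mathcal E:=\int_{\mathbb B}|J_y|^2$ sufficiently small, then
$J_y=e^{Cy+X}$ on $V$, with $C\in\fl$, $X\in\fz$, and
$|C|+|X|\lesssim\mathcal E^{1/2}$.
\end{Lemma}

\begin{proof}
Take a sequence of fields with $0<\mathcal E\to0$, and put
$r(y)=\mathcal E^{-1/2}(J_y-1)\ff$. We first show that $\Pi r$ is precompact in
$L^2(\mathbb B)$. Let $P_\zeta$ be the orthogonal projection onto $\cN(\zeta)$. By
Lemma \ref{alg}(a) and compactness of the sphere,
\begin{equation}\label{unif}
\sup_{|k|=1}\big\|\Pi\,1_{\{\zeta:|P_\zeta k|\le\tau\}}\big\|\to0
\qquad\text{as }\tau\to0 .
\end{equation}
Let $r'(y,\zeta)$ equal $r(y,\zeta)$ when $|y-P_\zeta y|\le1-\tau$, and zero
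otherwise. Then $r'$ solves \eqref{transport}, and
$\|r'\|_{L^2(2\mathbb B)}\le C_\tau$. If $y\in\mathbb B$ and $r'\ne r$, then
$|y|\ge1-\tau$ and $|P_\zeta y|^2\le2\tau$. So $\Pi(r-r')$ is small in
$L^2(\mathbb B)$ when $\tau$ is small, by \eqref{unif}. For a cutoff $\chi$,
\eqref{transport} bounds $|P_\zeta k|\,\widehat{\chi r'}(k,\zeta)$ in $L^2$. So the
high frequencies of $\Pi\chi r'$ are uniformly small, again by \eqref{unif}. This
proves precompactness.

By \eqref{near}, $\|r\|^2$ is therefore uniformly integrable. So the set where
$|J_y|>\mathcal E^{1/4}$ is negligible in $L^2$. Off this set,
$\mathcal E^{-1/2}\log J_y$ converges along a subsequence to some
$X(y)\in L^2(\mathbb B;\fz)$. For every $f\in\cD$, it follows that
$\mathcal E^{-1/2}(J_y-1)f\to X(y)f$ in $L^2(\mathbb B)$. Thus $X(y)$ solves
\eqref{transport}. After mollification, its first derivative lies in $\cQ_1(V)$ and
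its second derivative lies in $\cQ_2(V)$. By Lemma \ref{alg}(b), $X(y)=X_0+Cy$ with
$C\in\fl$.

We have shown that when $\mathcal E$ is small, multiplication by an exact field of
size $O(\mathcal E^{1/2})$ reduces $\mathcal E$ by a factor of four. By iteration,
the field is exact on $\mathbb B$. Dividing by this exact field, we may assume
$J_y=1$ on $\mathbb B$. Then the mean of $|J_y|^2$ over $(1+\tau)\mathbb B$ is
$O(\tau)$. For a fixed small $\tau$, the field is therefore exact on that ball, and
so equals $1$ there. Repeating this covers $V$.
\end{proof}

Realize $Y$ as a compact metric space with a continuous action
$v\cdot\omega$ of $V$. Choose a subspace $\cD_0\subset\cD$ of countable dimension
which contains the entries of $\ff$, is invariant under polynomials in $\zeta$, and
is dense in each spectral subspace $\{|\zeta|\le n\}$. By the ergodic theorem, there
is a set $Y_0$ of measure at least $0.99$ on which the following limits are uniform.
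The functions $y\mapsto\psi(Ry\cdot\omega)$ converge weakly to $\E\psi$ as
$R\to\infty$, for $\psi=\phi$ and for $\psi=|f-\phi|^4$. Here $\phi$ runs over a
countable dense subset of $C(Y)$ and $f$ over a basis of $\cD_0$. Also, the averages
of $|f_0|^2$ over large discs in $\R^2$ converge to $\|f_0\|^2$.

Take sequences $\omega,\omega'\in Y_0$, $R\to\infty$, and $L,L'\to1$ in $\cL$. Push
Lebesgue measure forward by $y\mapsto(y,RLy\cdot\omega,RL'y\cdot\omega')$. A
subsequence converges to $dy\,\lambda_y$, where each $\lambda_y$ is a $V$-invariant
self-joining. By the choice of $Y_0$, we may also pass to the limit in products of
up to four functions from $\cD_0$. Let $J_y$ be the operator of $\lambda_y$.

\begin{Lemma}\label{limit}
The family $J_y$ is a field.
\end{Lemma}

\begin{proof}
After a change of variables, we may assume $L=1$. Let $A_r$ denote the average over
a disc of radius $r$ in $\R^2$. Fix $f'\in\cD_0$. For $f\in\cD_0$, define
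\[
a_f(y)=A_r\Big(v\mapsto f(v\cdot\omega)\overline{f'(L'v\cdot\omega')}\Big)(Ry).
\]
For $p\in\cI$, the operator $p(D)$ annihilates $f'(L'v\cdot\omega')$, and
$p(\zeta)f=0$. By Leibniz's rule,
\begin{equation}\label{leib}
\sum_{|\beta|\ge1}\frac{(-D_y/R)^\beta}{\beta!}\,a_{p^{(\beta)}(\zeta)f}=0 .
\end{equation}
Multiplying by $R$ and passing to the limit gives \eqref{transport}. It remains to
show that almost all $\R^2$-ergodic components of $\lambda_y$ have the same
operator.

Fix $f$, a cutoff $\chi$, and $\eta>0$. The gradient of $\chi a_f$ is $O(R)$ in
$L^2$, so its frequencies above $C_\eta R$ contribute at most $\eta$. Write the
remaining frequencies as $Rtk$, with $|k|=1$ and $0\le t\le C_\eta$. For generators
$p_j$ of $\cI$, put
\[
q_j(\zeta)=t^{-1}\big(p_j(\zeta-tk)-p_j(\zeta)\big).
\]
These depend continuously on $(t,k)$, including $t=0$. By Lemma \ref{alg}(a), their
common zeros form a null set. So there are $f_j\in\cD_0$ with
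$\|f-\sum q_jf_j\|<\eta$. By compactness, finitely many choices suffice for all
$(t,k)$. Let $\phi_1,\dots,\phi_n$ be an orthonormal basis for the span of $f$ and
all the resulting vectors $p_j^{(\beta)}f_j$.

Multiply \eqref{leib} by $\chi$. The commutators are $O(1/R)$ in $L^2$. Taking
Fourier transforms and dividing by $t$, we obtain
\[
\|1_{|D|\ge K}(\chi a_f)\|_2\le\eta
+\eta\Big(\sum_i\|\chi a_{\phi_i}\|_2^2\Big)^{1/2}+C'_\eta/K .
\]
Let $R\to\infty$ and then $r\to\infty$. The sum tends to the integral of $\chi^2$
times the mean of $\sum_i|\langle J\phi_i,f'\rangle|^2$ over the ergodic components
of $\lambda_y$. By Bessel's inequality, this is at most $\|\chi\|_2^2\|f'\|^2$. So
for large $r$ and $K$, the sequence $\chi a_f$ is eventually within $C\eta$ of a
precompact family, where $C$ does not depend on $\eta$. It follows that
\[
\int\chi^2\operatorname{Var}_{\lambda_y}
\Big(A_r\big(f^{(1)}\overline{f'^{(2)}}\big)\Big)\,dy\le C\eta^2 .
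\]
Let $r\to\infty$ and $\eta\to0$. Then $\langle Jf,f'\rangle$ is the same for almost
all components, as required.
\end{proof}

\subsection*{Counting patterns}
For a tuple $\mathbf a$, let $\mathbf a_R(\omega,L)\in L^2(\mathbb B)$ be the
function $y\mapsto\mathbf a(RLy\cdot\omega)$. We fix a small $\epsilon$, then a large
$K$, and then a large $R_0$. All the maps $L,L'\in\cL$ below are within $O(1/R_0)$
of the identity.

Choose tuples $\ff^1,\dots,\ff^D$ in $\cD_0$ which form an $\epsilon/4$-net for
$\{e^X\ff:X\in\fz,\ |X|\le1\}$. Note that $D$ does not depend on $K$. Suppose that
$R\ge R_0$, that $\omega,\omega'\in Y_0$, and that
$\|\ff_R(\omega,L)-\ff_R(\omega',L')\|\le\epsilon$. Then there are $C\in\fl$ with
$|C|\le1$ and $i\le D$ such that
\begin{equation}\label{step}
\|\ff_{KR}(\omega,Le^{-C/R})-\ff^i_{KR}(\omega',L')\|\le\epsilon/2 .
\end{equation}
Otherwise, take counterexamples with $R_0\to\infty$. By Lemmas \ref{limit} and
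\ref{rigid}, the limit is $J_y=e^{Cy+X}$. So
$(e^{-Cy}\ff)^{(1)}=(e^X\ff)^{(2)}$ under $\lambda_y$. Since
$RLe^{-C/R}y=RLy-Cy+o(1)$ on $K\mathbb B$, this gives \eqref{step} in the limit,
which is a contradiction.

We need one more consequence of the ergodic theorem. If $r\to\infty$ and
$r(L-L')\to B$, then $\|\ff_r(\omega,L)-\ff_r(\omega,L')\|^2$ tends to
$\int_{\mathbb B}\|(e^{By}-1)\ff\|^2$. So there is a $c_1>0$, independent of
$\epsilon$, such that
\begin{equation}\label{free}
cr\|L-L'\|-\epsilon\le\|\ff_r(\omega,L)-\ff_r(\omega,L')\|\le Cr\|L-L'\|+\epsilon
\end{equation}
whenever $\omega\in Y_0$, $r\ge R_0$, and $r\|L-L'\|\le c_1$.

Choose $Y_1\subset Y_0$ of measure at least $1/2$, on which the averages of $1_{Y_0}$
over large balls in $V$ converge uniformly. We may assume that $Y_1$ splits into
finitely many classes, on each of which $\ff_{R_0}(\omega,1)$ has diameter at most
$\epsilon$. Apply \eqref{step} repeatedly, comparing each member of a class with one
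representative and subdividing according to $i$. At the scale $R=K^jR_0$, we get
$O(D^j)$ classes and maps $L(\omega)$ such that $\ff_R(\omega,L(\omega))$ has diameter
at most $\epsilon$ on each class. The changes in $L(\omega)$ sum to $O(1/R_0)$.

Two independent points lie in the same class with probability $\gtrsim D^{-j}$. Here
and below, the constants in $\gtrsim$ and $\lesssim$ are independent of $j$. Let
$\Lambda$ be a maximal $\epsilon/R$-separated set in the $O(1/R_0)$-neighborhood of
$1$ in $\cL$. By a change of variables and \eqref{free}, any such pair satisfies
$\|\ff_{R/2}(\omega,L)-\ff_{R/2}(\omega',1)\|\le C\epsilon$ for some $L\in\Lambda$.

Call a pair $(\omega,\omega')$ \emph{good for $L$} if $\omega\in Y_0$ and the function
$|\ff(Lv\cdot\omega)-\ff(v\cdot\omega')|^2$ has mean at most $C'\epsilon^2$ over each
ball $r\mathbb B$ with $r\le R/4$, and over the disc of radius $R/4$ in $\R^2$. Take
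$C'$ large. By the maximal inequality and Fubini's theorem, if a pair is as in the
last paragraph, then $(Lv\cdot\omega,v\cdot\omega')$ is good for at least half of the
$v$ with $|v|\le R/4$. For fixed $L$ and $v$, this map preserves the product measure.
Therefore
\[
\sum_{L\in\Lambda}\mathbb P(\text{good for }L)\gtrsim D^{-j}.
\]
A pair cannot be good for both $L$ and $L'$ when $4c_1/R\le\|L-L'\|\le c_1/R_0$. This
follows from \eqref{free} with $r=c_1/\|L-L'\|$, since $\epsilon$ is small. So each
pair is counted a bounded number of times, and a pair is good for some $L$ with
probability $\gtrsim D^{-j}$.

Let $O_\theta$ be rotation by $\theta$. For a nonnegative radial bump function $\chi$
supported in $\{|x|\le1/4\}\subset\R^2$, define
\[
S(\theta)=\int\chi(x)f_0(T_{RO_\theta x}\omega)\overline{f_0(T_{Rx}\omega')}\,dx .
\]
By Lemma \ref{alg}(c) and the choice of $f_0$, a good pair has
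$\sup_\theta|S(\theta)|\gtrsim1$. On the other hand, $S$ and $S'$ are waves in each of
the variables $\omega,\omega'$. Lemma \ref{prod} and Minkowski's inequality bound their
$L^4$ norms by their $L^2$ norms. Hence
\[
\|S(\theta)\|_4^2+R^{-2}\|S'(\theta)\|_4^2\lesssim
b(\theta):=\iint(1+R|O_{-\theta}\xi-\xi'|)^{-2}\,d\sigma(\xi)d\sigma(\xi').
\]
We may assume $\alpha\le1$. Then $\sup b\lesssim R^{-\alpha}$, and
$\int b\lesssim R^{-1}$. By the fundamental theorem of calculus,
\[
\E\sup_\theta|S(\theta)|^4\lesssim R\int b^2\lesssim R^{-\alpha}.
\]
So $D^{-j}\lesssim K^{-\alpha j}$ for all large $j$. This is false once $K^\alpha>D$,
and Theorem \ref{gauss} follows.

\section{End of Proof of Theorem 1.1}

It remains to prove Proposition \ref{tubes}. This will be a consequence of the
following estimate, which we prove in the next section.

\begin{Lemma}\label{osc}
For $0<\gamma<1$ there is a $\kappa(\gamma)>0$ such that the following holds for large
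$\lambda$. Let $\lambda^{-(1-\gamma)/2}\le\beta\le1$. Let $\nu_1,\nu_2$ be complex
measures on $[-\frac12,\frac12]$ with
\[
\sum_{|I|=r}|\nu_i|(I)^2\le r^{1/2}\qquad\text{for dyadic }r\in[(\lambda\beta)^{-1},1],
\]
where the sum is over dyadic intervals. Then
\[
\Big|\iint(1+\beta xy)^{i\lambda}\,d\nu_1(x)d\nu_2(y)\Big|\le\lambda^{-\kappa(\gamma)} .
\]
\end{Lemma}

Assume \eqref{frost}. In this section, constants which appear in exponents are absolute.

\subsection*{Thin sets}
Call a set $E\subset S^*M$ \emph{$(I,\Lambda)$-thin} if, for every closed interval
$J\subset I$, its intersection with any $J$-tube is covered by
$\Lambda e^{(|I|-|J|)/2}$ $I$-tubes. The whole space is $(I,Ce^{|I|/2})$-thin.
Enlarging $E$ by a bounded $d_I$-distance multiplies $\Lambda$ by a constant.

Thin sets can be glued. Suppose $E_i$ is $(I_i,\Lambda_i)$-thin with $\Lambda_i\ge1$,
and $I=\bigcup I_i$ is an interval. Then
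\begin{equation}\label{glue}
\textstyle\bigcap E_i\text{ is }\big(I,\prod C\Lambda_i\big)\text{-thin.}
\end{equation}
To see this, start from $J$ and adjoin the $I_i$ one at a time, so that each meets the
interval $J'$ already formed. A $J'$-tube lies in a $(J'\cap I_i)$-tube. So its
intersection with $E_i$ is covered by $C\Lambda_ie^{|I_i\setminus J'|/2}$ tubes for
$J'\cup I_i$.

Let $\mathcal J$ be the family of intervals $I$ with $[-m,m]\subset I\subset[-N,N]$ and
endpoints in $sm\mathbb Z$. Its size depends only on $s$.

\begin{Lemma}\label{cover}
If $n_0$ is large in terms of $A$ and $s$, then there are $(I,e^{Cs|I|})$-thin sets
$E_I$, for $I\in\mathcal J$, such that
\[
\mu\Big(S^*M\setminus\bigcup E_I\Big)\le Cs^{-2}\mu(\cG)+o(1).
\]
\end{Lemma}

\begin{proof}
For $n_0\le n\le N-m$, consider the points with
$\mu(\cT_{[-n,n]}(z))\ge e^{-(1+s)n}$. Let $H_n$ be the $e^{-(N-m)}$-neighborhood of this
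set. Packing disjoint tubes and using \eqref{frost}, we find that $H_n$ is
$([-n,n],CA^2e^{2sn})$-thin. There is a cutoff adapted to $[-N+m,N-m]$ which vanishes
off $\cG$ and equals one off $\bigcup H_n$. So Egorov's theorem gives
\[
\mu\{z:g_tz\notin\textstyle\bigcup H_n\}\le\mu(\cG)+o(1)\qquad\text{for }|t|\le m .
\]
Discard the points $z$ for which this happens at more than $s^2m$ integers
$t\in[-m,m]$. By Markov's inequality, they have the measure allowed in the lemma.

Take any other $z$. To each integer $t\in[-m,m]$, attach an interval $[t-n,t+n]$ with
$g_tz\in H_n$ if possible, and attach $[t-1,t+1]$ otherwise. The union is an interval
$I'$ between $[-m,m]$ and $[-N,N]$. Choose a subcover of multiplicity at most two. If
$n_0\ge s^{-2}$, it has $O(s^2|I'|)$ members. So for a given $I'$, there are at most
$e^{Cs|I'|}$ possible lists of intervals. By \eqref{glue}, each list defines an
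$(I',e^{Cs|I'|})$-thin set, if $n_0$ is large. Finally, round $I'$ outward to an
interval of $\mathcal J$. This costs a factor $Ce^{sm}$, and there are $O(N^2)$ choices
of $I'$.
\end{proof}

\subsection*{Decomposing the eigenfunction}
Take a partition of unity subordinate to $[-N,N]$-tubes $\theta$ of bounded overlap, and
let $B_\theta$ be the corresponding operators. They sum to the identity microlocally near
$S^*M$, and $\sum\|B_\theta\psi\|^2\le C\|\psi\|^2$. Up to $O(h^\infty)$, each acts in a
geodesic tube in $M$ of radius $O(h^\rho)$.

We use two facts about propagation. Let $0\le T\le2N$. By Egorov's theorem, applied to a
cutoff adapted to $[T-N,N]$,
\begin{equation}\label{local}
B_{\theta'}U(T)B_\theta=O(h^\infty)\quad\text{unless}\quad
d_{[T-N,N]}(\theta,g_{-T}\theta')\le C .
\end{equation}
This also holds for lifts to $\HH$. Secondly,
\begin{equation}\label{disp}
\|B_{\theta'}U(T)B_\theta\|\le Ch^{-\eps}e^{-T/2}\qquad\text{for }0\le T\le N/2 .
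\end{equation}
Indeed, for $T\ge2$ the frequency localized propagator on $\HH$ has kernel
$O(h^{-3/2}e^{-T/2}(1+|d-T|/h)^{-2})$, where $d$ is the distance. We may take it to be
supported in $|d-T|\le1$, at the cost of $O(h^\infty)$ in operator norm. By \eqref{local},
boundedly many lifts matter. For these, the circles about points of one tube cross the
other transversally. Schur's test gives \eqref{disp}.

\begin{Lemma}\label{sparse}
For any time $t_*$, we can write $e=\sum\psi+O_s(\mu(\cG)^{1/2})+o(1)$ in $L^2$, with
$O_s(1)$ terms of norm $O_s(1)$. Each term has a number $b\in[t_*,t_*+N]$ with the
following property. Let $b\le b'\le b+N$ and $x_\theta=\|B_\theta U(b'-N)\psi\|$. For
$0\le l\le2N$, sort the $\theta$ into groups $\Theta$, according to a cover by
$[N-l,N]$-tubes of bounded overlap. Then
\begin{equation}\label{sparseq}
\sum_\Theta\Big(\sum_{\theta\in\Theta}x_\theta\Big)^2\le h^{-Cs}e^{b'-b}e^{N-l/2}.
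\end{equation}
\end{Lemma}

\begin{proof}
We may take $t_*=0$. Let $\chi_I$ be a cutoff to $E_I$ adapted to $I$. Order
$\mathcal J$ by right endpoints and put
$\tilde\chi_I=\chi_I\prod_{I'<I}(1-\chi_{I'})$. This function is adapted to
$[-N,\max I]$, and $\sum\tilde\chi_I$ lies in $[0,1]$ and equals one on $\bigcup E_I$.
Let $t_j=-2N+2jm$ for $0\le j\le k=10/s$, and
\[
A_j=\sum_I\Op_{t_j}(\tilde\chi_I\circ g_{t_j}).
\]
By Lemma \ref{cover}, $\|e-A_je\|\le C_s\mu(\cG)^{1/2}+o(1)$. So the same bound holds for
$e-A_k\cdots A_0e$.

Expand this product. In one term, let $[a_j,b_j]=t_j+I_j$ and
$c_j=\tilde\chi_{I_j}\circ g_{t_j}$. Put
\[
a=\min a_j\le-2N,\qquad b=\max b_j\in[0,N],\qquad\tau_j=\max_{i\le j}b_i-N .
\]
The $\tau_j$ are nondecreasing and $b_j-N\le\tau_j\le t_j$. Since $c_j$ is adapted to
$[t_j-N,b_j]$, the term equals
\[
\psi=\Op_{\tau_k}(c_k)\cdots\Op_{\tau_0}(c_0)e
\]
up to $O(h^\eps)$. The intervals $[a_j,b_j]$ cover $[a,b]$. Apply \eqref{glue} to a
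subcover of multiplicity two, together with $[b,b']$. It shows that
$E=\bigcap g_{-t_j}E_{I_j}$ is $([a,b'],\Lambda)$-thin with
$\Lambda=h^{-Cs}e^{(b'-b)/2}$. This remains true after bounded enlargements of the sets
$E_{I_j}$.

Let $\psi_0$ be the result of applying only the factors with $\tau_j\le a+N$. For these
$j$, the interval $[a_j,b_j]$ lies in $[\tau-N,\tau+N]$ whenever $\tau_j\le\tau\le a+N$.
So by Egorov's theorem, $U(a+N)\psi_0$ is still microlocalized near the orbits from
$g_{-t_j}E_{I_j}$, up to $O(h^\infty)$. Put $y_\theta=\|B_\theta U(a+N)\psi_0\|$.

Now propagate from time $a+N$ to time $b'-N$, a duration $d=b'-a-2N\ge0$. Insert
$\sum B_\theta$ at both ends, at the remaining times $\tau_j$, and at $O(1)$ other times
so that each step is at most $N/2$. We get a sum over sequences of tubes. By \eqref{disp},
a sequence which starts at $\theta$ contributes at most
$h^{-C\eps k}e^{-d/2}y_\theta$, and $\eps k=s$. By \eqref{local}, a sequence is negligible
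unless it is shadowed over $[a,b']$ by an orbit from the enlarged set $E$. Each
$[a,b']$-tube accounts for boundedly many sequences.

Since $E$ is thin, at most $C\Lambda e^{d/2}$ of these sequences start at a given tube,
and at most $C\Lambda e^{(d+2N-l)/2}$ end in a given group. By Schur's test, the left side
of \eqref{sparseq} is at most
\[
h^{-Cs}e^{-d}\Lambda^2e^{d+N-l/2}\sum y_\theta^2 .
\]
This proves the lemma.
\end{proof}

Reversing time gives a second decomposition $e\approx\sum\psi'$. Each $\psi'$ has a number
$a\in[t_*-N,t_*]$. The numbers $x'_\theta=\|B_\theta U(a+N)\psi'\|$ satisfy
\eqref{sparseq} with $b'=b$, when grouped by $[-N,l-N]$-tubes.

\subsection*{Pairing the two decompositions}
Fix $\gamma>0$ much smaller than $\kappa(1/2)$ and $1/2$. Then choose $s$ much smaller than
$\gamma$ and $\kappa(\gamma)$. Let $\chi\in\mathcal S(\R)$ satisfy $\chi(0)=1$, with
$\hat\chi$ supported in $(-1,1)$. Then
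\[
1=\langle\chi(P-h^{-1})e,e\rangle .
\]
Decompose the first $e$ by Lemma \ref{sparse}, with $t_*=0$. For each term $\psi$,
decompose the second $e$ by the reversed version, with $t_*=b+\gamma N$. It suffices to
show that
\begin{equation}\label{pair}
\langle\chi(P-h^{-1})\psi,\psi'\rangle=o(1).
\end{equation}
For then $1\le C_s\mu(\cG)^{1/2}+o(1)$, where $C_s$ is independent of $A$.

Put $b'=\max(b,a+sN)$, $w=b'-a$, and $T=2N-w$. Then $sN\le w\le(1-\gamma)N$. Moreover,
\begin{equation}\label{cases}
\text{either }b'=b,\qquad\text{or }w=sN\text{ and }b'-b\le2\gamma N .
\end{equation}
The left side of \eqref{pair} is the pairing of $U(b'-N)\psi$ with $U(a+N)\psi'$ through
$\chi(P-h^{-1})U(T)$. Up to a negligible error, this operator has the kernel
$h^{-1/2}e^{-T/2}e^{id/h}q(d)$ on $\HH$, where $q$ has bounded derivatives and is supported
in $|d-T|\le1$.

Split both functions into tubes. The tubes $\theta$ on the left describe orbits during
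$[b'-2N,b']$, and the tubes $\theta'$ on the right describe orbits during $[a,a+2N]$. Assign
each $\theta$ to a cell $c$, from a cover by $[a,b']$-tubes of bounded overlap, and fix a
lift of each cell. By \eqref{local}, we may pair all the $\theta$ in $c$ with all the lifts
$\theta'$ which are within a bounded distance of $c$ during $[a,b']$. Every pair omitted in
this way is negligible.

Fix $c$. By an isometry, assume its orbit is the upward imaginary axis, passing through $i$
at the midpoint of $[a,b']$. Write the variables of the kernel as $x+iy$ and $-1/(x'+iy')$.
On the supports, $y,y'\approx e^{-T/2}$ and $x,x'=O(e^{-w/2})$. A tube $\theta$ confines $x$
to within $O(e^{-w/2-T})$ of its backward endpoint. Two tubes in $c$ stay close for a further
time $l$ before $a$ exactly when these endpoints differ by $O(e^{-w/2-l})$. The same holds
for $x'$ and the forward endpoints. We have
\[
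2\cosh d=\frac{(1+xx')^2+x^2y'^2+x'^2y^2+y^2y'^2}{yy'} .
\]
Since $T\ge N$ and $w+T=2N$, this gives
\[
d=-\log(yy')+2\log(1+xx')+O(h^{2\rho}).
\]
The error has the same bound after differentiation in the variables rescaled to unit size.
So we can separate variables in the error and the amplitude by a Fourier series, at a cost
$h^{-C\eps}$.

The piece of the function in $\theta$ has $L^1$ norm $O(h^{\rho/2}x_\theta)$. Integrate out
$y,y'$, and rescale $x,x'$ to $[-\frac12,\frac12]$. The contribution of $c$ is then bounded
by
\[
h^{-C\eps}e^{-T/2}\sup\Big|\iint(1+\beta xx')^{2i/h}\,d\nu(x)d\nu'(x')\Big|,
\qquad\beta=Ce^{-w}.
\]
The supremum is over $|\nu|\le\nu_c$ and $|\nu'|\le\nu'_c$. Here $\nu_c$ is a sum over the
$\theta$ in $c$ of measures of mass $x_\theta$, each carried by an interval of length
$O(e^{-T})$, and $\nu'_c$ is similar. Apply \eqref{sparseq} with $w+l$ in place of $l$. For
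$r=e^{-l}\ge e^{-T}$, it gives
\[
\sum_c\sum_{|I|=r}\nu_c(I)^2\le h^{-Cs}e^{b'-b}e^{T/2}r^{1/2}.
\]
This extends to $r\ge h/(2\beta)$, at a cost $h^{-C\eps}$. There are $O(N)$ dyadic values of
$r$. So there are numbers $m_c$ with $\sum m_c^2\le h^{-Cs}e^{b'-b}$ such that
$\nu_c/(m_ce^{T/4})$ satisfies the hypothesis of Lemma \ref{osc}, with $\lambda=2/h$. The
same holds for $\nu'_c$, with $\sum m_c'^2\le h^{-Cs}$.

Apply Lemma \ref{osc} and sum over $c$ by the Cauchy-Schwarz inequality. In the first case
of \eqref{cases}, the left side of \eqref{pair} is $O(h^{\kappa(\gamma)-Cs})$. In the second
case, it is $O(h^{\kappa(1/2)-\gamma-Cs})$. Both tend to zero. So Lemma \ref{osc} implies
Proposition \ref{tubes}.

\section{Proof of Lemma 4.1}

We use two known results. The first is the double large sieve of Bombieri-Iwaniec \cite{BI}.
For complex measures $\pi_1,\pi_2$ on a bounded subset of $\R^k$,
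\begin{equation}\label{sieve}
\Big|\iint e^{i\sum R_jX_jY_j}\,d\pi_1(X)d\pi_2(Y)\Big|^2\lesssim
D_1D_2\prod_j(1+|R_j|),
\end{equation}
where $D_i=(|\pi_i|\times|\pi_i|)\{|X_j-X_j'|\le|R_j|^{-1}\text{ for all }j\}$.

The second is the case of dimension $1/2$ of the main theorem of
Orponen-Puliatti-Py\"or\"al\"a \cite{OPP}. For every $t<3/2$ there is a $p$ with the following
property. If a measure $\pi$ on $\{(x,x^2):|x|\le1\}$ gives mass at most $r^{1/2}$ to every
disc of radius $r$, then
\begin{equation}\label{opp}
\int_{|k|\le R}|\hat\pi(k)|^p\,dk\le C_tR^{2-t}\qquad\text{for }R\ge1 .
\end{equation}

Suppose Lemma \ref{osc} fails. Then along a sequence, the integral has size at least
$\lambda^{-o(1)}$, and $\beta=\lambda^{-b+o(1)}$ with $0\le b<1/2$. Pigeonhole the masses of
dyadic intervals over a slowly growing number of scales, from the finest to the coarsest. This
splits each $\nu_i$ into a negligible part and $\lambda^{o(1)}$ uniform pieces. Passing to one
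pair of pieces and a subsequence, we may assume that every occupied interval of length
$\lambda^{-t}$ has $|\nu_i|$-mass $\lambda^{-H_i(t)+o(1)}$, for $0\le t\le1-b$. The functions
$H_i$ are nondecreasing and $1$-Lipschitz. The size of the integral gives $H_i(0)=0$, and the
hypothesis gives
\[
E_i(t):=H_i(t)-t/2\ge0 .
\]
Call $t$ \emph{regular} for $H_i$ if $H_i(t')>H_i(t)$ for all $t'>t$. The point $0$ is regular.
If $H_i(t)<H_i(t')$, then $[t,t')$ contains a regular point.

We first derive a family of inequalities by Vinogradov's method. Let $t_1,t_2\ge0$ satisfy
$0<b+t_1+t_2<1$, and put
\[
r_j=1-j(b+t_1+t_2).
\]
Let $k$ be the largest $j$ with $r_j\ge0$. We claim that if $k=1$, or if each $t_i$ is regular
for $H_i$, then
\begin{equation}\label{vin}
\sum_{j=1}^k\sum_{i=1}^2\big(E_i(t_i+r_j)-E_i(t_i)\big)\le0 .
\end{equation}

Restrict $\nu_i$ to intervals of length $\lambda^{-t_i}$, and normalize their lengths and
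masses. For some pair of intervals, the integral is still at least $\lambda^{-o(1)}$. We use the
identity
\[
A+Bx+Cy+Dxy=\frac{(A+Bx)(A+Cy)}{A}\Big(1+\frac{(AD-BC)xy}{(A+Bx)(A+Cy)}\Big).
\]
After bi-Lipschitz changes of the two variables, it turns the phase into
$\lambda\log(1+\beta'xy)$, with $\beta'=\lambda^{-b-t_1-t_2+o(1)}$. By Taylor's formula, we may
replace this by $\sum_{j\le k}R_jx^jy^j$, where $|R_j|=\lambda^{r_j+o(1)}$. Apply H\"older's
inequality in each variable with a large integer exponent $q$. Then apply \eqref{sieve} to the
power sums $X_j=x_1^j+\dots+x_q^j$ and $Y_j=y_1^j+\dots+y_q^j$. This gives
\begin{equation}\label{large}
\lambda^{-o(1)}\le\lambda^{r_1+\dots+r_k}D_1D_2 .
\end{equation}
Here $D_i$ is the probability that two independent $q$-tuples from the $i$th normalized measure
have $j$th power sums within $|R_j|^{-1}$, for all $j\le k$.

Now \eqref{vin} will follow if we show that for any $\eta>0$ and large $q$,
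\begin{equation}\label{newton}
\log_\lambda D_i\le\eta-\sum_{j\le k}\big(H_i(t_i+r_j)-H_i(t_i)\big).
\end{equation}
For $k=1$, fix all the variables but one. For $k>1$, take a small $u>0$. By regularity, we can
choose $q$ so large that, outside a negligible event, $k$ points of the first tuple are
$\lambda^{-u}$-separated. Call them $x_1,\dots,x_k$, and fix all the other variables. Given also
$x_{j+1},\dots,x_k$, the first $j$ power sums of $x_1,\dots,x_j$ are known to within
$O(|R_j|^{-1})$. By Newton's identities, so are the coefficients of $\prod_{l\le j}(X-x_l)$. Hence
$x_j$ lies in boundedly many intervals of length $O(\lambda^{ku}|R_j|^{-1})$. Integrating in
$x_1,\dots,x_k$ proves \eqref{newton}.

Put $\ell=1/2-b>0$. We next prove
\begin{equation}\label{reflect}
E_1(t)=E_2(1-b-t)\ \text{ on }[0,1-b],\qquad E_1(t)=E_2(\ell-t)\ \text{ on }[0,\ell].
\end{equation}
In each case, the difference of the two sides is nonpositive at the left endpoint and nonnegative
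at the right endpoint. So it suffices to show that the difference is nonincreasing. For the first
identity, this is \eqref{vin} with $k=1$. That identity shows that the terms with $j=1$ in
\eqref{vin} always cancel. For the second, we need $H_1'(t)+H_2'(\ell-t)\le1$ wherever both
derivatives exist. We may assume both are positive. Then $t_2=\ell-t$ is regular, and there are
regular points $t_1=t-r$ with $r\downarrow0$. Here $k=2$ and $r_2=2r$. Divide \eqref{vin} by $2r$
and let $r\to0$. This proves \eqref{reflect}. In particular, $E_2(\ell)=0$.

Now let $r_0=\min(\ell,1/6)$. We claim that $H_2$ is constant on $[\ell-r_0,\ell]$. Otherwise there
is a regular point $t_2=\ell-r$ with $0<r<r_0$. Take $t_1=0$, so that $k=2$ and $r_2=2r$. The first
measure has dimension at least $1/2$ down to the scale $\lambda^{-2r}$, up to a factor
$\lambda^{o(1)}$. Mollify it at that scale and apply \eqref{opp}. For large $q$, both power sums
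agree to within $O(\lambda^{-2r})$ with probability at most $\lambda^{-3r+\eta}$. Now fix all the
variables but one, and fix the dyadic interval of length $\lambda^{-2r}$ which contains the last.
By uniformity,
\[
\log_\lambda D_1\le2\eta-3r-H_1(r_1)+H_1(2r).
\]
Averaging this with \eqref{newton} gives $\log_\lambda D_1\le2\eta-H_1(r_1)-3r/2$. Use
\eqref{newton} for $D_2$, and insert both bounds in \eqref{large}. The terms involving $r_1$ cancel,
as before. Letting $\eta\to0$, we obtain
\[
H_2(\ell+r)-H_2(\ell-r)\le r/2 .
\]
But $H_2(\ell+r)-H_2(\ell)\ge r/2$, since $E_2(\ell)=0$. So $H_2(\ell)=H_2(\ell-r)$, which
contradicts regularity. This proves the claim.

Thus $E_2(\ell-r)=r/2$ for $0\le r\le r_0$. Since $E_2(t)\le t/2$, we must have $r_0\le\ell/2$. So
$r_0=1/6$ and $b\le1/6$. Suppose $b>0$. Then \eqref{vin} with $t_1=t_2=0$ shows that $E_2(1-jb)=0$
for $1\le j\le1/b$. One of these points lies in $[\ell-1/6,\ell)$, which is a contradiction. Suppose
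instead that $b=0$. Take $t_2=0$ and regular points $t_1=t\downarrow0$. Then \eqref{vin} gives
\[
\sum_{j\le1/t}E_2(1-jt)\le t^{-1}E_1(t)\le1/2 .
\]
The left side tends to infinity, because $E_2$ is continuous, nonnegative, and not identically zero.
This contradiction proves Lemma \ref{osc}, and with it Proposition \ref{tubes} and Theorem \ref{main}.

\end{document}
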